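\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\E}{\mathbb E}
\newcommand{\Rs}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\MI}{MI}
\newcommand{\kl}[2]{d(#1\,\|\,#2)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Weighted hypergraph containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
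\maketitle

\begin{abstract}
Let $\cH$ be a $k$-uniform hypergraph whose Janson parameters, for random sets of size $m_0$, satisfy $\Delta \le B\mu^2/m_0$. We show that every set $I \subseteq V(\cH)$ has a subset of size $O(Bm_0/\eps^2)$ which determines a \emph{weighted container} for $I$. This is a function which describes the local density of $I$ and, up to a normalised error of $\eps$, gives the correct lower bound on the number of edges induced by $I$. The size of the subset does not depend on $k$ and, for $k \ge 3$, is optimal up to an absolute constant.

As a consequence, Nenadov's probabilistic container theorem holds with no exceptional sets, for all $m = \Omega(Bm_0/\eps^3)$, and with the explicit constant $\gamma = (4-o(1))^k\eps^{k+1}$. We also deduce the counting version of the K\L R conjecture. All of this follows from a container theorem for arbitrary increasing functions, which needs no degree or moment assumption.
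\end{abstract}

\section{Introduction}

Let $\cH$ be a $k$-uniform hypergraph (a \emph{$k$-graph}) with at least one edge, on a set $V$ of $N$ vertices. Write $e(I)$ for the number of edges induced by $I \subseteq V$, and $\cI_\eps(\cH)$ for the family of all $C \subseteq V$ with $e(C) \le \eps e(\cH)$. If $I$ induces fewer edges than a random set of the same size, can the reason be read off from a few of its vertices? The scale at which one can hope for this is set by the parameters of Janson's inequality,
$$
  \mu_\cH(m) = e(\cH)(m/N)^k \qquad \text{and} \qquad \Delta_\cH(m) = \sum_{E \cap E' \ne \emptyset} (m/N)^{|E \cup E'|},
$$
where the sum is over ordered pairs of edges, possibly equal. Suppose that $1 \le m_0 \le N$ and
\begin{equation} \label{eq:janson}
  \Delta_\cH(m_0) \le B \mu_\cH(m_0)^2/m_0.
\end{equation}
Nenadov \cite[Theorem 1.1]{Nen} proved that there are then $\gamma, T > 0$, depending on $k$, $B$ and $\eps$, with the following property. For $m \ge Tm_0$, all but an $\eps^m$-fraction of the $m$-element sets $I$ either induce at least $\gamma\mu_\cH(m)$ edges, or are covered by $\eps m$ of their own vertices together with a member of $\cI_\eps(\cH)$ built from these vertices.

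This leaves out an exceptional family, and the constants are not specified. More importantly, it says nothing about a set which induces, say, half of the expected number of edges. Such a set may just be somewhat denser in one part of $V$ than in another, and a container which is a subset of $V$ cannot record this. We therefore let containers have weights. For $w \colon V \to [0,1]$, set $e(w) = \sum_{E \in \cH}\prod_{v \in E} w(v)$.

\begin{definition}
A \emph{test} is a function $\phi \colon V \times [0,1] \to [0,1]$ which is continuous in the second argument. Let $\Phi$ be a family of tests and $m, \eta > 0$. A function $w \colon V \to [0,1]$ is an \emph{$(m,\eta,\Phi)$-container} for $I \subseteq V$ if every $\phi \in \Phi$ satisfies
\begin{equation} \label{eq:container}
  \sum_{v \in I \colon w(v) < 1} \phi(v,w(v)) - \eta m \;\le\; \frac mN \sum_{v \in V} w(v)\phi(v,w(v)) \;\le\; \sum_{v \in I}\phi(v,w(v)) + \eta m.
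\end{equation}
\end{definition}

Informally, as far as the tests can tell, $I$ has density $wm/N$ where $w < 1$ and density at least $m/N$ where $w = 1$. The number $m$ only fixes the scale and need not be the size of $I$. Families of tests are always finite and non-empty, and logarithms are natural.

\begin{theorem}[Weighted Hypergraph Containers] \label{thm:weighted}
Let $\cH$ be a $k$-graph satisfying \eqref{eq:janson}, let $\eps,\eta \in (0,1]$, and let $\Phi$ be a family of tests. Suppose that
\begin{equation} \label{eq:s}
  \max\left\{\frac{64Bm_0}{\eps^2},\ \frac{12\log(8|\Phi|)}{\eta^2}\right\} \le s \le \min\{m,N\}.
\end{equation}
Then there is a map $F \mapsto w_F$ from $\cP(V)$ to $[0,1]^V$ such that every $I \subseteq V$ has a subset $F$, $|F| \le 2s$, for which $w_F$ is an $(m,\eta,\Phi)$-container for $I$ and
\begin{equation} \label{eq:count}
  e(I) \ge \bigl(e(w_F) - \eps e(\cH)\bigr)(m/N)^k.
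\end{equation}
\end{theorem}

As usual, we call $F$ the \emph{fingerprint} of $I$. No constant factor is lost in \eqref{eq:count}: a random set with density $w_Fm/N$ induces $e(w_F)(m/N)^k$ edges on average.

To get an ordinary container, use the test $\phi = 1$ and take $C = \{v \colon w_F(v) = 1\}$. Then $|I \setminus C| \le (1+\eta)m$ and $e(C) \le e(I)(N/m)^k + \eps e(\cH)$. A more careful rounding gives the following.

\begin{theorem} \label{thm:sets}
For every $\zeta \in (0,1)$ there is $c > 0$, depending only on $\zeta$, with the following property. Let $\cH$ be a $k$-graph satisfying \eqref{eq:janson}, let $\eps \in (0,1]$ and $t \ge cBm_0/\eps^2$. Then there is $f \colon \cP(V) \to \cI_\eps(\cH)$ such that every $I \subseteq V$ with
$$
  e(I) \le \eps\,\mu_\cH\bigl((4-\zeta)t\bigr)
$$
has a subset $F$ with $|F| \le cBm_0/\eps^2$ and $|F \cup (I \setminus f(F))| \le t$.
\end{theorem}

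Taking $t = \eps m$ shows that, for $k \ge 2$, Nenadov's theorem holds with probability $1$ and with
$$
  \gamma = (4-\zeta)^k\eps^{k+1} \qquad \text{and} \qquad T = cB/\eps^3.
$$
Thus $\gamma$ is independent of $B$, and $T$ is independent of $k$. Neither of the two bounds in Theorem \ref{thm:sets} can be improved.

\begin{theorem} \label{thm:lower}
\leavevmode
\begin{enumerate}[(a)]
  \item Let $k \ge 3$, $B \ge 12k^2$ and $0 < \eps \le 1/18$. For every sufficiently large $m_0$ there is a $k$-graph $\cH$ satisfying \eqref{eq:janson} such that, for every $f \colon \cP(V) \to \cI_\eps(\cH)$, some independent set $I$ has $|F \cup (I \setminus f(F))| > 10^{-6}Bm_0/\eps^2$ for all $F \subseteq I$.
  \item Let $k \ge 2$, $\zeta \in (0,1)$ and $0 < \eps < 2^{-k}$. There is $B$ such that Theorem \ref{thm:sets}, with $4+\zeta$ in place of $4-\zeta$, fails for these $k$, $\eps$, $B$ and every $c$.
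\end{enumerate}
\end{theorem}

The restriction on $B$ in (a) is mild, since \eqref{eq:janson} forces $B \ge k^2$ whenever $m_0 \le N/2$. These lower bounds concern statements about all sets $I$. We do not claim them for the weaker statement which allows exceptional sets.

The assumption \eqref{eq:janson} plays no part in the construction of the containers, and neither does the hypergraph. For $y \in [0,1]^V$, let $\Rs(y)$ be the random set which contains each $v$ independently with probability $y(v)$. For an increasing function $G \colon \cP(V) \to \mathbb R$, put
$$
  \Lambda_G(y) = -\log \E\, \ee^{-G(\Rs(y))}.
$$
The following is our most general result.

\begin{theorem} \label{thm:general}
Let $V$ be a set of size $N$, let $m_0 \ge 1$ and $\eta \in (0,1]$. Let $\Phi$ be a family of tests and $\cG$ a family of at most $2^{m_0}$ increasing functions on $\cP(V)$. Suppose that
$$
  \max\{6m_0,\ 12\log(8|\Phi|)/\eta^2\} \le s \le \min\{m,N\}.
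$$
Then there is a map $F \mapsto w_F$ such that every $I \subseteq V$ has a subset $F$, $|F| \le 2s$, for which $w_F$ is an $(m,\eta,\Phi)$-container for $I$ and
\begin{equation} \label{eq:general}
  \Lambda_G\Bigl(\frac{m_0}{N}w_F\Bigr) \le \E\, G\Bigl(\Rs\Bigl(\frac{m_0}{m}\one_I\Bigr)\Bigr) + \frac{32m_0^2}{s} \qquad \text{for every } G \in \cG.
\end{equation}
\end{theorem}

Theorem \ref{thm:weighted} follows by taking for $G$ a multiple of $e(\cdot)$, and so it holds for $2^{m_0}$ hypergraphs simultaneously. The map is also \emph{online} in the sense of Saxton and Thomason \cite{STonline}: for any prescribed order of $V$, the weight $w_F(v)$ depends only on the elements of $F$ which precede $v$.

Let us compare these results with what is known. Hypergraph containers are due to Balogh, Morris and Samotij \cite{BMS} and to Saxton and Thomason \cite{ST}; see \cite{NP} for a short proof. The theorem of \cite{ST} covers all sets with few edges, but it guarantees only a small constant fraction of the count in \eqref{eq:count}. The dependence on the uniformity was improved by Balogh and Samotij \cite{BS}, Campos and Samotij \cite{CS}, and Campos and Cheng \cite{CC}. These three papers concern independent sets, and Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM} used \cite{CS} to treat sets whose edges are badly distributed. For independent $I$, Theorem \ref{thm:sets} already follows from \cite[Theorem B]{CS} and Janson's inequality.

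Theorem \ref{thm:general} can be seen as a counting version of \cite[Theorem B]{CS}, which also makes no assumption on the hypergraph. Indeed, let $G$ be $0$ on independent sets and very large elsewhere, and take $m_0 = pN$ and $m = s = pN/\delta$. Then $O(pN/\delta)$ vertices of an independent set determine a set $C$ which contains the remaining ones, and whose $p$-random subset is independent with probability $\ee^{-O(\delta pN)}$. This is the trade-off obtained in \cite{CS}.

Asymptotically correct counts are given by the dense model theorems of Conlon and Gowers \cite{CG}, of Allen, B\"ottcher, Lada and Mergoni Cecchelli \cite{ABLM}, and of Nenadov \cite{Nen26}. The last of these is the closest to our work, as it assumes \eqref{eq:janson} and builds its models from fingerprints. These theorems are for fixed $k$ and apply to subsets of a typical random set, where they also bound $e(I)$ from above. No such upper bound holds for arbitrary sets, because $m$ vertices may induce far more than $\mu_\cH(m)$ edges. To our knowledge, Theorem \ref{thm:weighted} is the first to give the correct lower bound for every set, and the first to give it with fingerprints of optimal size. In Section \ref{sec:application} we use it to prove the counting version of the K\L R conjecture.

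\subsection{Proof outline}

Suppose first that $I$ is drawn from a known distribution $\nu$. We pass through the vertices in order, and put each vertex of $I$ into $F$ with a small probability. On reaching $v$ we compute the probability that $v \in I$, given the part of $F$ seen so far. This forecast, divided by $m/N$ and capped at $1$, is $w_F(v)$. When the cap is active we lower the sampling probability, which keeps $F$ small however large $I$ is. A martingale argument shows that the forecasts pass the tests.

The main difficulty is that $I$ can have complicated correlations, whereas $\Lambda_G$ refers to independent choices. We show that the correlations cost little once $F$ is thinned to about $m_0$ elements. A set of that size carries only $O(m_0)$ units of information which would have helped the forecaster. Thinning scales the effect of this information by $m_0/s$, which gives the error term in \eqref{eq:general}.

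It follows that for each $\nu$ the resulting map works for some $I$ in the support of $\nu$. The Knaster--Kuratowski--Mazurkiewicz lemma then gives one $\nu$ whose map works for all $I$.

Several of these ideas have a history. Fingerprints are obtained by sampling in \cite{Nen,Nen26}. Kozma and Samotij \cite{KS} use entropy, and conditioning on a small sample, to approximate lower tails by product measures. Passing from a known distribution to the worst case by a minimax or fixed point argument, and asking tests to be continuous, are standard in the theory of calibrated forecasts \cite{FV,KF,VTS}.

\section{Proof of the weighted containers}

We identify $V$ with $\{1,\dots,N\}$. For $S \subseteq V$ we write $S_{<v} = \{u \in S \colon u < v\}$, and similarly $S_{>v}$ and $S_{\ge v}$. The proof rests on two lemmas. The first compares a random set with its own forecasts.

\begin{lemma} \label{lemma:decoupling}
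Let $0 < \tau \le 1/6$ and $0 < r \le 1$, and let $\cG$ be a finite non-empty family of increasing functions. Let $F \subseteq V$ be a random set such that the random variables $x(v) = \Pr[v \in F \mid F_{<v}]$ take values in $(0,r]$. Then
$$
  \E \max_{G \in \cG}\Bigl(\Lambda_G(\tau x) - 3\Lambda_{G/3}(\tau\one_F)\Bigr) \le 3\tau\Bigl(\log|\cG| + N\log\frac{1}{1-\tau r}\Bigr).
$$
\end{lemma}

The second compares a fixed set with a random sample of it.

\begin{lemma} \label{lemma:sampling}
Let $\tau$ and $\cG$ be as above, let $I \subseteq V$, $0 < \theta \le 1$ and $W = \Rs(\theta\one_I)$. Then
$$
  \E \max_{G \in \cG}\Bigl(\Lambda_G(\tau\one_W) - \E\,G(\Rs(\tau\theta\one_I))\Bigr) \le 2\tau\log|\cG|.
$$
\end{lemma}

Both are proved in Section \ref{sec:decoupling}. Here we deduce Theorems \ref{thm:general}, \ref{thm:weighted} and \ref{thm:sets}, in this order.

\begin{proof}[Proof of Theorem \ref{thm:general}]
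Set
$$
  p = m_0/N, \quad r = s/N, \quad q = m/N, \quad \theta = s/m, \quad \tau = m_0/s,
$$
so that $\theta q = r$, $\tau r = p$ and $\tau\theta = m_0/m$. Add the zero function to $\cG$. We then have $\log|\cG| \le m_0\log 3 \le 1.1m_0$. As $p \le 1/6$, we also have $N\log\frac1{1-p} \le 1.2m_0$.

\medskip\noindent\textbf{The map $F \mapsto w_F$.}
Let $\nu$ be a probability distribution on $\cP(V)$. Draw $I$ from $\nu$ with probability $9/10$, and uniformly from $\cP(V)$ otherwise. Given $I$, let $W = \Rs(\theta\one_I)$. We build $F \subseteq W$ by considering $v = 1,\dots,N$ in turn. On reaching $v$, the joint distribution of $I$ and $F_{<v}$ has been defined, and for $S \subseteq V$ we set
$$
  u_S(v) = \Pr[v \in I \mid F_{<v} = S_{<v}], \qquad w_S(v) = \min\{1, u_S(v)/q\}, \qquad \rho_S(v) = \min\{1, q/u_S(v)\}.
$$
These numbers depend on $S$ only through $S_{<v}$. If $v \in W$, we put $v$ into $F$ with probability $\rho_F(v)$, using fresh randomness.

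The event that $I = S_{<v} \cup \{v\}$ and $F_{<v} = S_{<v}$ has positive probability. Hence, by induction on $v$, all three numbers are well defined, positive, and continuous in $\nu$. Since $\rho_Su_S = qw_S$, we have
\begin{equation} \label{eq:rates}
  \Pr[v \in F \mid I, F_{<v}] = \theta\rho_F(v)\one_I(v) \qquad \text{and} \qquad \Pr[v \in F \mid F_{<v}] = rw_F(v).
\end{equation}

Call a pair of sets $(I,F)$ \emph{good for $\nu$} if $F \subseteq I$, $|F| \le 2s$, \eqref{eq:general} holds, and
\begin{equation} \label{eq:calibrated}
  \Bigl|\sum_{v \in I}\rho_F(v)\phi(v,w_F(v)) - q\sum_{v \in V}w_F(v)\phi(v,w_F(v))\Bigr| \le \eta m \qquad \text{for every } \phi \in \Phi.
\end{equation}
We have $0 \le \rho_F \le 1$, and $\rho_F(v) = 1$ whenever $w_F(v) < 1$. Thus \eqref{eq:calibrated} implies \eqref{eq:container}, and it is enough to find $\nu$ for which every $I$ belongs to a good pair.

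\medskip\noindent\textbf{Finding $F$.}
Fix $\nu$ and consider the random pair $(I,F)$. Given $\phi \in \Phi$, write $\phi_v = \phi(v,w_F(v))$, which is determined by $F_{<v}$, and
$$
  Z = \sum_{v \in F}\phi_v, \qquad a = r\sum_{v \in V}w_F(v)\phi_v, \qquad b = \theta\sum_{v \in I}\rho_F(v)\phi_v.
$$
Then $a \le s$, and \eqref{eq:calibrated} says that $|a-b| \le \eta s$. For every real $\lambda$ we have $\ee^{\lambda\phi_v} - 1 \le (\ee^\lambda-1)\phi_v$. Exposing the vertices one at a time, the two parts of \eqref{eq:rates} therefore give
\begin{equation} \label{eq:mgf}
  \E\exp\bigl(\lambda Z - (\ee^\lambda-1)a\bigr) \le 1 \qquad \text{and} \qquad \E\exp\bigl(\lambda Z - (\ee^\lambda-1)b\bigr) \le 1.
\end{equation}
Use one of these with $\lambda$ and the other with $-\lambda$. By the Cauchy--Schwarz inequality,
$$
  \E\exp\bigl(\tfrac12(1-\ee^{-\lambda})(b - \ee^\lambda a)\bigr) \le 1,
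$$
and the same holds with $a$ and $b$ exchanged. Take $\ee^\lambda = 1+\eta/2$, so that $1-\ee^{-\lambda} \ge \eta/3$. If $|a-b| > \eta s$ then, as $\min\{a,b\} \le s$, one of $b - \ee^\lambda a$ and $a - \ee^\lambda b$ exceeds $\eta s/2$. Hence \eqref{eq:calibrated} fails with probability at most $2|\Phi|\ee^{-\eta^2s/12} \le 1/4$. The first bound in \eqref{eq:mgf} is also valid for $\phi = 1$, and with $\lambda = \log 2$ it gives $\Pr[|F| > 2s] \le (\ee/4)^s < 1/10$.

Next, write $\bar G(I) = \E\,G(\Rs(\tau\theta\one_I))$, where $I$ is held fixed, and let
$$
  Y = \max_{G \in \cG}\bigl(\Lambda_G(pw_F) - \bar G(I)\bigr).
$$
Then $Y \ge 0$, because $0 \in \cG$. As $F \subseteq W$, we have $\Lambda_{G/3}(\tau\one_F) \le \Lambda_{G/3}(\tau\one_W)$, and so
$$
  Y \le \max_{G \in \cG}\bigl(\Lambda_G(pw_F) - 3\Lambda_{G/3}(\tau\one_F)\bigr) + 3\max_{G \in \cG}\bigl(\Lambda_{G/3}(\tau\one_W) - \bar G(I)/3\bigr).
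$$
Apply Lemma \ref{lemma:decoupling}, in which $x = rw_F$, to the first term. Apply Lemma \ref{lemma:sampling}, conditionally on $I$ and with the functions $G/3$, to the second. This gives
$$
  \E Y \le 3\tau(1.1+1.2)m_0 + 6\tau\cdot 1.1m_0 < 16m_0^2/s,
$$
so \eqref{eq:general} fails with probability at most $1/2$. Finally, $\nu(I) = 0$ with probability at most $1/10$. The four probabilities add up to less than $1$. Therefore some pair $(I,F)$ with $\nu(I) > 0$ is good for $\nu$.

\medskip\noindent\textbf{Choosing $\nu$.}
The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} concerns closed subsets $K_i$ of the simplex of probability distributions on a finite index set. It states that if every $\nu$ lies in some $K_i$ with $\nu(i) > 0$, then the sets $K_i$ have a common point.

For $I \subseteq V$, let $K_I$ be the set of all $\nu$ for which some pair $(I,F)$ is good. For a fixed pair, being good is a system of non-strict inequalities between continuous functions of $\nu$, so $K_I$ is closed. We have just verified the covering condition. Any $\nu \in \bigcap_I K_I$ gives the required map.
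\end{proof}

Before continuing, we record that \eqref{eq:janson} implies
\begin{equation} \label{eq:B}
  B \ge k, \qquad \text{and} \qquad B \ge k^2 \ \text{ if } m_0 \le N/2.
\end{equation}
Indeed, let $p = m_0/N$. For $1 \le \ell \le k$ we have $p^{-\ell} \ge \ell/(kp)$, and $p^{-\ell} \ge \ell/p$ if $p \le 1/2$. It remains to use $\Delta_\cH(m_0) = p^{2k}\sum_{E \cap E' \ne \emptyset}p^{-|E \cap E'|}$ and $\sum_{E,E'}|E \cap E'| = \sum_v\deg(v)^2 \ge k^2e(\cH)^2/N$.

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Let $p = m_0/N$, $\Delta = \Delta_\cH(m_0)$, and $G(S) = \lambda e(S)$ with $\lambda \ge 0$. We use Janson's inequality \cite{Jan} in the form
\begin{equation} \label{eq:laplace}
  \Lambda_G(pw) \ge \lambda p^ke(w) - \lambda^2\Delta/2 \qquad \text{for every } w \in [0,1]^V,
\end{equation}
and recall its proof. Let $R = \Rs(pw)$ and $\Psi(\lambda) = \E\,\ee^{-\lambda e(R)}$, and let $X_E$ count the edges inside $R$ which meet $E$. Harris's inequality gives $\E[\ee^{-\lambda e(R)} \mid E \subseteq R] \ge (1 - \lambda\E[X_E \mid E \subseteq R])\Psi(\lambda)$. Multiplying by $\Pr[E \subseteq R]$ and summing over $E \in \cH$, we get $-\Psi'/\Psi \ge p^ke(w) - \lambda\Delta$, which integrates to \eqref{eq:laplace}.

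By \eqref{eq:B} we have $s \ge 6m_0$, so Theorem \ref{thm:general} applies with $\cG = \{G\}$. Take $\lambda = 8m_0/\sqrt{s\Delta}$. Then \eqref{eq:general} and \eqref{eq:laplace} give
$$
  p^ke(w_F) - (m_0/m)^ke(I) \le \frac{\lambda\Delta}{2} + \frac{32m_0^2}{\lambda s} = 8m_0\sqrt{\Delta/s} \le 8\mu_\cH(m_0)\sqrt{Bm_0/s} \le \eps p^ke(\cH).
$$
Multiplying by $(m/m_0)^k$ gives \eqref{eq:count}.
\end{proof}

To obtain a set from $w$ we keep each vertex with probability about $w(v)$. This misses about $\frac mN\sum_v w(v)(1-w(v)) \le m/4$ vertices of $I$, which is where the constant $4$ comes from.

\begin{proof}[Proof of Theorem \ref{thm:sets}]
If $t \ge N$ we can take $F$ and $f(F)$ to be empty, so assume $t < N$. Set
$$
  \xi = 1/\lceil 200/\zeta\rceil, \qquad L = \lceil k^2/(\eps\xi^3)\rceil, \qquad m = (4-\zeta/2)t.
$$
For large $c$, \eqref{eq:B} gives first $m_0 \le N/2$, then $B \ge k^2$, and then $L \le t < N$. In a random partition of $V$ into $L$ classes whose sizes differ by at most one, two given vertices share a class with probability at most $1/L$. We can therefore fix such a partition $V_1,\dots,V_L$ in which at most $\xi\eps e(\cH)$ edges have two vertices in one class.

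Let $a \colon V \to \{\xi,2\xi,\dots,1\}$ be constant on each class. Let $\phi_a(v,z)$ be $1$ for $z \le a(v)$, be $0$ for $z \ge a(v)+\xi$, and be linear in between. Let $\Phi$ consist of these at most $\xi^{-L}$ tests. We apply Theorem \ref{thm:weighted} with $\xi\eps$ as $\eps$, with $\eta = \xi$, and with $s$ equal to the left-hand side of \eqref{eq:s}. Since $B \ge k^2$, we have $s = O_\zeta(Bm_0/\eps^2)$. Thus $2s \le \xi cBm_0/\eps^2 \le \xi t$ for large $c$, and in particular $s \le \min\{m,N\}$.

Given $F$, write $w = w_F$ and
$$
  C_a = \{v \colon w(v) \ge a(v)\}, \qquad S_a = \sum_{v \in V}w(v)\phi_a(v,w(v)).
$$
If there is $a$ with $e(C_a) \le \eps e(\cH)$ and $S_a \le (1/4+3\xi)N$, choose one and set $f(F) = C_a$. Otherwise set $f(F) = \emptyset$.

Now let $I$ be as in the theorem, and let $F$ be its fingerprint. We have $e(I) \le (1-\zeta/8)\eps\mu_\cH(m)$, so \eqref{eq:count} gives $e(w) \le (1-\zeta/8+\xi)\eps e(\cH)$. Choose $a$ uniformly at random. Then $\Pr[v \in C_a] \le w(v)$, and different classes are independent. Hence
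$$
  \E\,e(C_a) \le e(w) + \xi\eps e(\cH) \le (1-\xi)\eps e(\cH),
$$
and $e(C_a) \le \eps e(\cH)$ with probability at least $\xi$. Moreover, $\E\,\phi_a(v,w(v)) \le 1 - w(v) + 2\xi$, so $\E S_a \le (1/4+2\xi)N$. The variance of $S_a$ is at most $\frac14\sum_i|V_i|^2 \le N^2/(2L)$. By Chebyshev's inequality, $S_a > (1/4+3\xi)N$ with probability at most $\xi/2$. A suitable $a$ therefore exists, and $f(F) = C_a$ for one of them.

Every $v \notin C_a$ has $w(v) < 1$ and $\phi_a(v,w(v)) = 1$. The first inequality in \eqref{eq:container} now gives
\[
  |F| + |I \setminus C_a| \le \xi t + (1/4+4\xi)m \le (1-\zeta/8+17\xi)t \le t. \qedhere
\]
\end{proof}

\section{Decoupling} \label{sec:decoupling}

Let $\kl ab = a\log\frac ab + (1-a)\log\frac{1-a}{1-b}$, with the usual conventions. This function is jointly convex, and it satisfies the variational inequality
\begin{equation} \label{eq:gibbs}
  a\lambda \le \kl ab + \log(1-b+b\ee^\lambda) \qquad \text{for every } \lambda \in \mathbb R.
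\end{equation}
We write $\MI$ for mutual information. If $\xi$ is a $\{0,1\}$-valued random variable and $p \in (0,1)$, then
\begin{equation} \label{eq:MI}
  \MI(\xi;Z \mid Y) = \E\,\kl{\E[\xi \mid Y,Z]}{\E[\xi \mid Y]} \le \E\,\kl{\E[\xi \mid Y,Z]}{p}.
\end{equation}
We also need a substitute for the triangle inequality.

\begin{claim} \label{claim:triangle}
If $0 \le a \le b \le 1/2$ and $0 < y < 1$, then $\kl ay \le 2\kl ab + 2\kl by$.
\end{claim}
\begin{proof}
We may assume $b > 0$. With $\lambda = \log\frac{y(1-b)}{b(1-y)}$ we have $\kl ay = \kl ab + \kl by + (b-a)\lambda$, so we may also assume $\lambda > 0$. Let $\psi(z) = \log\E\,\ee^{z(\xi-b)}$, where $\xi$ is a Bernoulli variable with mean $b$. Then $\psi(\lambda) = \kl by$, and \eqref{eq:gibbs} gives $(b-a)\lambda \le \kl ab + \psi(-\lambda)$. As $b \le 1/2$, the odd moments of $\xi-b$ are non-negative, and so $\psi(-\lambda) \le \psi(\lambda)$.
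\end{proof}

In both lemmas we replace a set by a product measure one vertex at a time.

\begin{claim} \label{claim:hybrid}
Let $G$ be increasing, $y \in [0,1]^V$ and $A \subseteq V$. Then
\begin{equation} \label{eq:hybrid}
  \Lambda_G(y) - G(A) = \sum_{v \in V}\Bigl(\one_A(v)\log(1-h_v) - \log(1-y(v)h_v)\Bigr),
\end{equation}
where $h_v \in [0,1)$ depends only on $G$, on $A_{>v}$ and on $y(1),\dots,y(v-1)$.
\end{claim}
\begin{proof}
Let $z_v(S) = \E\exp\bigl(-G(\Rs(y)_{<v} \cup S)\bigr)$, and define $h_v$ by $1-h_v = z_v(A_{>v} \cup \{v\})/z_v(A_{>v})$. Then
$$
  z_v(A_{\ge v}) = (1-h_v)^{\one_A(v)}z_v(A_{>v}) \qquad \text{and} \qquad z_{v+1}(A_{\ge v+1}) = (1-y(v)h_v)z_v(A_{>v}).
$$
The sum in \eqref{eq:hybrid} therefore telescopes to $\log z_1(A) - \log z_{N+1}(\emptyset) = \Lambda_G(y) - G(A)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:decoupling}]
Let $G \in \cG$ attain the maximum, with ties broken in a fixed way. Thus $G$ is a random variable determined by $F$. Given $F$, let $P$ be the distribution of $\Rs(\tau\one_F)$, and draw $A$ from the distribution
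$$
  Q(A) = P(A)\exp\bigl(\Lambda_{G/3}(\tau\one_F) - G(A)/3\bigr).
$$
Put $\kappa = \E\log(Q(A)/P(A))$, so that
\begin{equation} \label{eq:kappa}
  3\,\E\Lambda_{G/3}(\tau\one_F) = \E\,G(A) + 3\kappa.
\end{equation}
For $0 \le v \le N$ let $Z_v = (A_{>v},G)$. For $v \in V$ define
$$
  a_v = \Pr[v \in A \mid F_{<v},Z_v], \qquad b_v = \Pr[v \in F \mid F_{<v},Z_v],
$$
and set
$$
  X = \sum_{v}\E\,\kl{a_v}{\tau x(v)}, \qquad J = \sum_v\E\,\kl{b_v}{x(v)} = \sum_v\MI(\one_F(v);Z_v \mid F_{<v}).
$$
Both sums are finite.

Apply Claim \ref{claim:hybrid} with $y = \tau x$. The pair $(F_{<v},Z_v)$ determines $h_v$ and $y(v)$. Conditioning on this pair and using \eqref{eq:gibbs} with $\lambda = \log(1-h_v)$, we obtain
\begin{equation} \label{eq:X}
  \E\bigl[\Lambda_G(\tau x) - G(A)\bigr] \le X.
\end{equation}
We now bound $X$ in terms of $J$, and then $J$ in terms of $X$.

Let $c_v = \Pr[v \in A \mid F,A_{>v}]$. Since $P$ is a product measure and $Q/P$ is decreasing, we have $c_v \le \tau\one_F(v)$. The chain rule for relative entropy, applied from the last vertex to the first, gives $\kappa = \sum_v\E\,\kl{c_v}{\tau\one_F(v)}$. The pair $(F_{<v},Z_v)$ is a function of $(F,A_{>v})$. Taking conditional expectations and using convexity, we get
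$$
  a_v \le \tau b_v \qquad \text{and} \qquad \sum_v\E\,\kl{a_v}{\tau b_v} \le \kappa.
$$
Convexity also gives $\kl{\tau b_v}{\tau x(v)} \le \tau\kl{b_v}{x(v)}$. By Claim \ref{claim:triangle},
\begin{equation} \label{eq:XJ}
  X \le 2\kappa + 2\tau J.
\end{equation}

For the other direction, let $M_v = \MI(F_{<v};Z_{v-1})$ for $1 \le v \le N+1$. Then $M_1 = 0$ and $M_{N+1} = \MI(F;G) \le \log|\cG|$. By the chain rule for mutual information,
\begin{align*}
  M_{v+1} &= \MI(F_{<v};Z_v) + \MI(\one_F(v);Z_v \mid F_{<v}),\\
  M_v &= \MI(F_{<v};Z_v) + \MI(\one_A(v);F_{<v} \mid Z_v).
\end{align*}
Subtract, sum over $v$, and apply \eqref{eq:MI} with $p = \tau r$. This gives
$$
  J = M_{N+1} + \sum_v\MI(\one_A(v);F_{<v} \mid Z_v) \le \log|\cG| + \sum_v\E\,\kl{a_v}{p}.
$$
For $0 < y \le p$ we have $\kl ap - \kl ay = a\log\frac yp + (1-a)\log\frac{1-y}{1-p} \le \log\frac1{1-p}$. Therefore
$$
  J \le X + U, \qquad \text{where } U = \log|\cG| + N\log\frac1{1-p}.
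$$
Substituting into \eqref{eq:XJ} and using $\tau \le 1/6$, we conclude that $X \le 3\kappa + 3\tau U$. Together with \eqref{eq:kappa} and \eqref{eq:X}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:sampling}]
Let $G$, now a function of $W$, attain the maximum, and let $A = \Rs(\tau\theta\one_I)$ be independent of $W$. We have to bound $\E[\Lambda_G(\tau\one_W) - G(A)]$. Apply Claim \ref{claim:hybrid} with $y = \tau\one_W$. The terms with $v \notin I$ vanish. For $v \in I$, condition on $(W_{<v},A_{>v},G)$, which determines $h = h_v$. The conditional expectation of the term of $v$ is
\begin{equation} \label{eq:term}
  \tau\theta\log(1-h) - b_v\log(1-\tau h), \qquad \text{where } b_v = \Pr[v \in W \mid W_{<v},G].
\end{equation}
Let $\lambda = -\log(1-\tau h)/(2\tau)$. By Bernoulli's inequality,
$$
  2(\ee^\lambda-1) = \int_0^h(1-\tau z)^{-1-1/(2\tau)}\,dz \le \int_0^h\frac{dz}{1-z} = -\log(1-h).
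$$
By \eqref{eq:gibbs},
$$
  -b_v\log(1-\tau h) = 2\tau b_v\lambda \le 2\tau\kl{b_v}{\theta} + 2\tau\theta(\ee^\lambda-1).
$$
Hence \eqref{eq:term} is at most $2\tau\kl{b_v}{\theta}$. Finally, $\sum_{v \in I}\E\,\kl{b_v}{\theta} = \MI(W;G) \le \log|\cG|$.
\end{proof}

\section{Lower bounds}

For part (a) of Theorem \ref{thm:lower} we take a hypergraph which needs many containers, and let it make up only a $\Theta(\eps)$-fraction of $\cH$. Its contribution to $\Delta/\mu^2$ is then scaled by $\Theta(\eps^2)$.

\begin{proof}[Proof of Theorem \ref{thm:lower}(a)]
Let $j = \lfloor 1/(9\eps)\rfloor \ge 2$ and $n = \lfloor Bm_0j^2/64\rfloor$. Since $j \ge 1/(18\eps)$, we have $n/9 \ge 10^{-6}Bm_0/\eps^2$. Let $\ell$ be large in terms of all the other parameters, and let $D = \mathbb F_2^{2\ell} \setminus \{0\}$. A \emph{block} is the bipartite graph between two copies of $D$ in which $x$ and $y$ are adjacent if $\langle x,y\rangle = 1$. Let $\Gamma$ be the disjoint union of $n$ blocks. It is regular, it has $M = n|D|$ vertices on each side, and $M^2/(2n) \le e(\Gamma) \le M^2/n$.

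Take two further sets $U$ and $U'$ of size $M$, so that $N = 4M$. The edges of $\cH_1$ are all unions of an edge of $\Gamma$ with $k-2$ vertices of $U$. Let $\cH_2$ be a $k$-graph on $U'$ with $(j-1)e(\cH_1)$ edges, to be chosen shortly. There is room for it when $m_0$ is large, as $e(\cH_1)/\binom Mk = O(1/n)$. Set $\cH = \cH_1 \cup \cH_2$.

We first check \eqref{eq:janson}. Here $p = m_0/N$, and asymptotic notation refers to $m_0 \to \infty$. If $E$ is a uniformly random edge of a $k$-graph, then
$$
  1 + \Delta(m_0)/\mu(m_0)^2 \le \sum_{S \subseteq V}\Pr[S \subseteq E]^2p^{-|S|}.
$$
For a complete hypergraph on $M$ vertices, of uniformity at most $k$, this sum is at most $(1+4k/m_0)^k$. For $\Gamma$ it is at most $1 + 8/m_0 + 32n/m_0^2$. For $\cH_1$ it is at most the product of these two bounds, so
$$
  m_0\Delta_{\cH_1}(m_0)/\mu_{\cH_1}(m_0)^2 \le 4k^2 + 8 + 32n/m_0 + o(1).
$$
Since $k \ge 3$, we have $\mu_{\cH_2}(m_0) = \Omega(m_0^k/n) = \Omega(m_0^2)$. Averaging over all choices of $\cH_2$, with the pairs $E = E'$ counted separately, we find one with
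$$
  m_0\Delta_{\cH_2}(m_0)/\mu_{\cH_2}(m_0)^2 \le m_0\bigl((1+4k/m_0)^k - 1\bigr) + m_0/\mu_{\cH_2}(m_0) = 4k^2 + o(1).
$$
The two hypergraphs are vertex-disjoint and $e(\cH_1) = e(\cH)/j$. Hence
$$
  m_0\Delta_\cH(m_0)/\mu_\cH(m_0)^2 \le k^2 + 2 + B/2 + 4k^2 + o(1) \le B.
$$

Now fix $m_0$ and let $\ell \to \infty$. Independently in each block, choose a uniformly random subspace $P$ of dimension $\ell$, and take $P \setminus \{0\}$ on one side and $P^\perp \setminus \{0\}$ on the other. These vertices, together with all of $U$, form an independent set $I$. We claim that every $C \in \cI_\eps(\cH)$ satisfies
\begin{equation} \label{eq:cover}
  \Pr\bigl[|I \setminus C| \le n/9\bigr] = O(N^{-n/8}).
\end{equation}
As there are only $O(N^{n/9})$ sets $F$ of size at most $n/9$, this implies (a).

We may assume $|U \setminus C| \le n/9$. Then $C$ spans at most a $(j\eps+o(1))$-fraction of the edges of $\Gamma$, and $j\eps \le 1/9$. By Lindsey's lemma, $|\sum_{x \in S,y \in S'}(-1)^{\langle x,y\rangle}| \le 2^\ell\sqrt{|S||S'|}$ for all $S,S' \subseteq D$. So if $C$ contains at least half of each side of a block, it spans at least a $(1/4-o(1))$-fraction of the edges of that block. It follows that in at least $n/2$ blocks, $C$ misses at least half of one side.

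Both $P$ and $P^\perp$ are uniformly distributed, and the events $x \in P$, for $x \in D$, are pairwise negatively correlated. By Chebyshev's inequality, the part of $I$ in such a block lies in $C$ with probability at most $2/(2^\ell-1) = O(N^{-1/2})$. If $|I \setminus C| \le n/9$, this has to happen in at least $n/4$ of these blocks, which gives \eqref{eq:cover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(b)]
Let $t \to \infty$ through the integers and $N = t^3$. Split $V$ into $X$ and $Y$ with $|X| = \lceil(1-\zeta/20)N\rceil$. Put a random $k$-graph of constant density on each part, with the densities chosen so that $X$ spans a $(2^k\eps+o(1))$-fraction of all edges. By Chernoff's inequality we can fix an outcome $\cH$ in which this holds, $e(\cH) = \Omega(N^k)$, and every $S \subseteq X$ has $e(S) = ((|S|/|X|)^k+o(1))e(X)$. As $\Delta_\cH(1) = O(1)$ and $\mu_\cH(1) = \Omega(1)$, \eqref{eq:janson} holds with $m_0 = 1$ and some $B$ independent of $t$. Every $C \in \cI_\eps(\cH)$ has $|C \cap X| \le (1/2+o(1))|X|$.

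Let $I$ consist of $n = \lceil(2+\zeta/10)t\rceil$ independent uniform samples from $X$. They are distinct with probability $1-o(1)$. For large $t$,
$$
  \E\,e(I) \le e(X)(n/|X|)^k = (1+o(1))\,\eps\,\mu_\cH(2nN/|X|) \le \eps\,\mu_\cH\bigl((4+\zeta/2)t\bigr).
$$
Thus $e(I) \le \eps\mu_\cH((4+\zeta)t)$ with probability bounded away from $0$.

Fix $c$ and $f$, and let $F$ consist of the samples in a given set of at most $cB/\eps^2$ positions. Given $F$, the other samples independently miss $f(F)$ with probability at least $1/2-o(1)$. Hence more than $t$ of them do so, except with probability $\ee^{-\Omega(t)}$. There are only polynomially many sets of positions. So some $I$ with $e(I) \le \eps\mu_\cH((4+\zeta)t)$ has $|I \setminus f(F)| > t$ for all $F \subseteq I$ with $|F| \le cB/\eps^2$.
\end{proof}

\section{Application: The counting K\L R conjecture} \label{sec:application}

Let $H$ be a graph with at least two edges, and let
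$$
  m_2(H) = \max\left\{\frac{e(H')-1}{v(H')-2} \colon H' \subseteq H,\ v(H') \ge 3\right\}.
$$
Take disjoint sets $V_i$ of size $n$, one for each $i \in V(H)$. Let $\cR(H,n,m)$ be the family of graphs $\Gamma$ which have exactly $m$ edges between $V_i$ and $V_j$ for each $ij \in E(H)$, and no other edges. Put $d = m/n^2$. We call $\Gamma$ \emph{$\eps$-regular} if $|e_\Gamma(X,Y) - d|X||Y|| \le \eps d|X||Y|$ whenever $ij \in E(H)$ and $X \subseteq V_i$, $Y \subseteq V_j$ have size at least $\eps n$. A copy of $H$ is \emph{canonical} if each $i$ is mapped into $V_i$.

The K\L R conjecture, proved in \cite{BMS,ST}, says that very few regular graphs have no canonical copy of $H$. Gerke, Marciniszyn and Steger \cite{GMS} conjectured that very few have noticeably less than the expected number.

\begin{theorem} \label{thm:klr}
For every such $H$ and all $\beta,\delta \in (0,1)$ there are $\eps, C > 0$ with the following property. If $Cn^{2-1/m_2(H)} \le m \le n^2$, then at most $\beta^m\binom{n^2}{m}^{e(H)}$ graphs in $\cR(H,n,m)$ are $\eps$-regular and have fewer than $(1-\delta)n^{v(H)}d^{e(H)}$ canonical copies of $H$.
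\end{theorem}

This was proved in \cite{GMS} for triangles, and for larger cliques under a stronger assumption on $m$. Veeranonchai \cite{Vee} treated $K_4$. Saxton and Thomason \cite{ST} obtained it for all $H$ with a small constant in place of $1-\delta$, and versions for subgraphs of random graphs appear in \cite{CGSS,Nen26}. In \cite{Nen26}, Nenadov mentions an unpublished manuscript of his on this conjecture. We have not seen it, and we make no claim of priority for Theorem \ref{thm:klr}.

For a function $g$ and a set $S$, write $g(S)$ for the sum of $g$ over $S$. We use the weak regularity lemma of Frieze and Kannan \cite{FK}. It states that for all $K,\sigma > 0$ there is $Q$ such that, for every $g \colon V_i \times V_j \to [0,K]$, there are partitions of $V_i$ and $V_j$ with the following property. They cut $V_i \times V_j$ into at most $Q$ cells, and the function $\bar g$ obtained by averaging $g$ over each cell satisfies $|(g-\bar g)(X \times Y)| \le \sigma n^2$ for all $X \subseteq V_i$ and $Y \subseteq V_j$.

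\begin{proof}[Proof of Theorem \ref{thm:klr}]
We may assume that $H$ has no isolated vertices. If $H$ is a matching, the number of canonical copies is exactly $m^{e(H)}$, so we may also assume $m_2(H) \ge 1$. Let $k = e(H)$ and $\xi = \delta/(8k)$, and choose $K \ge 2\ee k/\xi$ with $\ee^k(2\ee k/(K\xi))^\xi \le \beta$. Let $\sigma = \xi/K^k$, let $Q$ be given by the weak regularity lemma, and set $\eps = \sigma/(5Q)$. Let $C$ be sufficiently large. Note that $n \ge C$.

Let $V = \bigcup_{ij \in E(H)}V_i \times V_j$, so that $N = kn^2$, and let $\cH$ be the $k$-graph on $V$ formed by the $n^{v(H)}$ canonical copies of $H$. Put $m_0 = n^{2-1/m_2(H)} \ge n$. Grouping pairs of copies by the graph $H'$ formed by their common edges, we get
$$
  \Delta_\cH(m_0)/\mu_\cH(m_0)^2 \le \sum_{H'}n^{-v(H')}(m_0/N)^{-e(H')} \le (2k)^k/m_0.
$$
Let $\Phi$ consist of the indicators of the sets $X \times Y \subseteq V_i \times V_j$, so $|\Phi| \le k4^n$. Apply Theorem \ref{thm:weighted} with $Kkm$ as $m$, $\sigma$ as $\eps$, and $\eta = \eps/(Kk)$. We can take $s = O(m_0)$, and then $2s \le \xi m$ for large $C$.

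Write $g_F = Kw_F$ and $D_F = \{v \colon w_F(v) = 1\}$. Every $\Gamma \in \cR(H,n,m)$ then has a subset $F$, $|F| \le \xi m$, such that the number of canonical copies in $\Gamma$ is at least
\begin{equation} \label{eq:copies}
  d^k\bigl(e(g_F) - \xi n^{v(H)}\bigr), \qquad \text{where } e(g_F) = K^ke(w_F),
\end{equation}
and such that, for all $X \times Y \subseteq V_i \times V_j$,
\begin{equation} \label{eq:cuts}
  e_\Gamma(X,Y) - |\Gamma \cap D_F| - \eps m \le d\,g_F(X \times Y) \le e_\Gamma(X,Y) + \eps m.
\end{equation}
In particular $Kd|D_F| \le d\,g_F(V) \le 2km$.

Call $\Gamma$ \emph{exceptional} if $|\Gamma \cap D_F| \ge 2\xi m$. In that case $\Gamma$ contains $F$ and $\lceil\xi m\rceil$ further elements of $D_F$. A uniformly random member of $\cR(H,n,m)$ contains a given set $S$ with probability at most $d^{|S|}$. Summing over all $F$ with $Kd|D_F| \le 2km$, we see that the proportion of exceptional graphs is at most
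$$
  \sum_F d^{|F|}\binom{|D_F|}{\lceil\xi m\rceil}d^{\lceil\xi m\rceil} \le (1+d)^N\left(\frac{2\ee k}{K\xi}\right)^{\xi m} \le \beta^m.
$$

Suppose now that $\Gamma$ is $\eps$-regular and not exceptional, and write $g = g_F$. By enlarging sets of size below $\eps n$, regularity gives $e_\Gamma(X,Y) \le d|X||Y| + 4\eps m$ for all $X$ and $Y$. Hence \eqref{eq:cuts} implies
$$
  g(X \times Y) \le |X||Y| + \sigma n^2/Q \qquad \text{and} \qquad g(V_i \times V_j) \ge (1-3\xi)n^2.
$$
Apply the weak regularity lemma to each pair $V_i \times V_j$, and let $\hat g = \min\{\bar g,1\}$. By the first inequality, the truncation removes weight at most $\sigma n^2$ from each pair. Thus $|(g-\hat g)(X \times Y)| \le 2\sigma n^2$ for all $X$ and $Y$, and $\hat g$ has average at least $1-4\xi$ on each pair. As $\prod z_i \ge 1 - \sum(1-z_i)$ for $z_i \in [0,1]$, we get $e(\hat g) \ge (1-4k\xi)n^{v(H)}$.

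Finally, replace $\hat g$ by $g$ on one pair $V_i \times V_j$ at a time. Once the vertices in the other classes are fixed, the remaining factors form a product of a non-negative function on $V_i$ and a non-negative function on $V_j$, bounded by $K^{k-1}$. Each replacement therefore changes the count by at most $2\sigma K^{k-1}n^{v(H)} \le 2\xi n^{v(H)}$. So $e(g) \ge (1-6k\xi)n^{v(H)}$, and \eqref{eq:copies} is at least $(1-\delta)n^{v(H)}d^k$.
\end{proof}

\end{document}
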